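# The Pattern Matrix Method: An Optimal Trade-off and a Limit to Lifting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sherstov's pattern matrix method shows that the $(n,t,f)$-pattern matrix has quantum communication complexity $\Omega(d\log(n/t))$, where $d$ is the approximate degree of $f$. We show that Bob alone must pay this cost. If Alice sends $a$ qubits, then Bob sends at least $\frac14 d\log\frac{n/t}{101(1+a/d)}-O(1)$, for any number of rounds and any prior entanglement. This trade-off is optimal up to constants. We then ask whether $d$ can be replaced by the quantum query complexity $Q(f)$, which would give a lossless lifting theorem for quantum protocols. It cannot: we construct partial Boolean functions $f$ whose composition with any fixed gadget has quantum communication complexity $O(Q(f)^{0.96})$.

## 1. Introduction

In two-party communication, Alice holds $x$, Bob holds $y$, and they wish to evaluate $F(x,y)\in\{-1,1\}$. We write $Q^*_\delta(F)$ for the number of qubits they must exchange to do so with error $\delta$, given any entangled state in advance. One of the few general tools for bounding this quantity is the pattern matrix method of Sherstov [17].

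Let $f$ be a Boolean function on $\{0,1\}^t$, let $t\mid n$, and put $m=n/t$. Split $[n]$ into $t$ blocks of size $m$, and let $\mathcal V$ be the family of sets that meet each block once. Alice receives $x\in\{0,1\}^n$, and Bob receives $V\in\mathcal V$ and $w\in\{0,1\}^t$. The *$(n,t,f)$-pattern matrix* is
$$F(x,(V,w))=f(x|_V\oplus w).$$
Its complexity is bounded in terms of the $\epsilon$-approximate degree $\deg_\epsilon(f)$.

**Theorem 1.1** (Sherstov). *For $\epsilon\in[0,1)$ and $\delta<\epsilon/2$,*
$$Q^*_\delta(F)\ge\frac14\deg_\epsilon(f)\log\frac nt-\frac12\log\frac3{\epsilon-2\delta}.$$

Two questions remain. First, the players' inputs have very different lengths, and the theorem does not say how the cost can be divided between them. Second, approximate degree is only a lower bound on the bounded-error quantum query complexity $Q(f)$ [3]. Query algorithms yield protocols [6], so the natural strongest form of Theorem 1.1 would have $Q(f)$ in place of the degree. We answer both questions.

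### 1.1. Our results

Our first result strengthens Theorem 1.1 to a trade-off. It holds for partial functions as well.

**Theorem 1.2** (asymmetric communication). *Let $F$ be the $(n,t,f)$-pattern matrix. Let $\epsilon\in[0,1)$, $\delta<\epsilon/2$, and $d=\deg_\epsilon(f)\ge1$. Suppose that a protocol with prior entanglement computes $F$ with error $\delta$, with Alice sending $a$ qubits and Bob sending $b$ qubits. Then*
$$b\ge\frac d4\log\frac{n/t}{101(1+a/d)}-\frac12\log\frac1{\epsilon-2\delta}.$$

Thus Bob must send $\Omega(d\log(n/t))$ qubits even when Alice sends $d\,(n/t)^{0.99}$, once $n/t$ is large. For parity, and for every function with a decision tree of depth $O(d)$, deterministic protocols match the trade-off up to constants (Proposition 4.1). Here is an application.

**Corollary 1.3** (lopsided disjointness). *Let Alice hold a subset of a universe of size $2n$ and Bob a subset of size $t$, where $t\mid n$ and $n/t$ is sufficiently large. In any quantum protocol that decides disjointness with error $1/7$, either Alice sends more than $\sqrt t\,(n/t)^{0.99}$ qubits or Bob sends $\Omega(\sqrt t\log(n/t))$.*

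Our second result shows that the degree cannot be replaced by $Q(f)$. For a gadget $g\colon\mathcal X\times\mathcal Y\to\{-1,1\}$, let $f\circ g$ be the problem in which each input bit of $f$ is the value of $g$ on its own pair of inputs. A pattern matrix with $n/t$ fixed is such a composition.

**Theorem 1.4** (no lossless lifting). *There are partial Boolean functions $f_N$, for infinitely many $N$, such that*
$$Q(f_N)=\Omega(N^5/\log^2N)\qquad\text{and}\qquad Q^*_{1/3}(f_N\circ g)=O(N^{19/4}\log^2N)$$
*for every fixed gadget $g$.*

The input length of $f_N$ is exponential in a power of $N$. For search problems it can be made much smaller, so that even a loss polylogarithmic in the input length is ruled out.

**Corollary 1.5.** *For every constant $\delta\in(0,1)$, there are search problems with a promise, on $2^{O(N^\delta)}$ input bits, that satisfy both bounds of Theorem 1.4.*

We do not settle the lifting question for total functions or for gadgets of polynomial size, and we have not optimized the exponent. Theorem 1.4 also leaves room for lifting with a polynomial loss.

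### 1.2. Our techniques

Sherstov's proof combines a dual polynomial with a bound on the spectral norm of a pattern matrix. For Theorem 1.2 we extend the spectral bound to all even moments of matrix-valued functions. The main step is a one-block inequality with a complex parameter, proved by a Gaussian expansion whose weights turn out to be nonnegative.

Theorem 1.4 exploits a resource that the players get for free. With no communication, they can obtain random strings $x,y$ with $\mathbb E[x_iy_i]=\rho z_i$, where $z$ is part of the input to $f$. Our function asks for a weak quantum commitment to such a pair, followed by the values of many random linear forms in it. The players answer locally. A query algorithm has no such strings, and we show that it must make new queries for each answer.

Several ingredients are borrowed:

- The commitment is made by Regev's reduction [16], as used in [11, 19].
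- Its analysis uses Zhandry's compressed oracles [21].
- The challenges come from Fiat–Shamir hashing, which we handle with [8].
- The key operator identity is the one behind Mermin's inequality [13].
- We amplify by the multiplicative adversary method [12, 18].
- The output is hidden in a lookup table, in the spirit of [1].

### 1.3. Organization

Section 2 collects preliminaries. Sections 3 and 4 prove Theorem 1.2. Sections 5 and 6 construct the problem behind Theorem 1.4, Section 7 gives the protocol, and Section 8 proves the query lower bound. Section 9 discusses related work.

## 2. Preliminaries

Logarithms are to base 2, and $\mathrm i=\sqrt{-1}$. We write $\|A\|$ for the operator norm, $\|A\|_p$ for the Schatten norm, and $A\preceq B$ when $B-A$ is positive semidefinite. For a matrix-valued function $W$ on a finite set, $\|W\|_{(p)}=(\mathbb E\|W\|_p^p)^{1/p}$ under the uniform distribution. The characters of the cube are $\chi_S(u)=(-1)^{\sum_{i\in S}u_i}$. In a protocol, the order of messages is fixed and Bob gives the output.

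### 2.1. Approximation

For a partial function $f$, we let $\deg_\epsilon(f)$ be the least degree of a polynomial that is within $\epsilon$ of $f$ on its domain and at most $1+\epsilon$ in absolute value on the rest of the cube.

We use the following duality [17, §3]. The uniform distance from $h\colon\{0,1\}^t\to\mathbb R$ to the polynomials of degree less than $d$ equals $\max\sum_z\psi(z)h(z)$, taken over all $\psi$ with $\sum_z|\psi(z)|\le1$ and $\hat\psi(S)=0$ for $|S|<d$.

### 2.2. Quantum queries

**Theorem 2.1** (Bennett et al. [5]). *Suppose that a $q$-query algorithm distinguishes two inputs with error $1/3$. Run it on the first input and measure the address of a uniformly random query. The result is a position where the inputs differ with probability $\Omega(q^{-2})$.*

**Theorem 2.2** (Don, Fehr, and Majenz [8]). *Let $\mathcal A$ make $q$ queries to a uniformly random function $G$ and output distinct points $P_1,\dots,P_T$ and a string $\sigma$. There is an algorithm $\mathcal S$ that runs $\mathcal A$ once as a black box, answering its queries to $G$, and behaves as follows. It announces $T$ points one at a time, receiving after each a fresh uniform element of the range of $G$. It outputs a numbering $P_1,\dots,P_T$ of these points and a string $\sigma$. If $\Theta_j$ is the value received for $P_j$, then every predicate $\mathcal P$ obeys*
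$$\Pr_{\mathcal S}[\mathcal P(P,\Theta,\sigma)]\ge(2q+1)^{-2T}\Pr_{\mathcal A}[\mathcal P(P,G(P),\sigma)].$$

## 3. Moments of pattern matrices

We start with a single block.

**Lemma 3.1.** *Let $p\ge2$ be even, let $A_1,\dots,A_m,B_1,\dots,B_m$ be complex square matrices of the same order, and let $\zeta\in\mathbb C$ satisfy $|\zeta|^2\le m/(4\pi p)$. Then*
$$\mathop{\mathbb E}_{x\in\{-1,1\}^m}\Big\|\frac1m\sum_{j}(A_j+\zeta x_jB_j)\Big\|_p^p\le\mathop{\mathbb E}_{j\in[m],\,u\in\{-1,1\}}\|A_j+uB_j\|_p^p.\tag{3.1}$$

*Proof.* Put $r=\sqrt{m/(4p)}$ and fix $\omega\in\{\pm1,\pm\mathrm i\}$. Let $g_j,h_j$ be independent standard Gaussians, with $\bar h=\frac1m\sum h_j$. Define
$$Y=\mathop{\mathbb E}_{j,u}\big[(1+r(h_j-\bar h+\omega ug_j))(A_j+uB_j)\big].$$
Expanding $\|Y\|_p^p=\operatorname{tr}(Y^*Y)^{p/2}$ and averaging over the Gaussians gives
$$\mathbb E\|Y\|_p^p=\mathop{\mathbb E}_{(j_1,u_1),\dots,(j_p,u_p)}\big[\varpi\cdot\operatorname{tr}(D_1^*D_2D_3^*\cdots D_p)\big].\tag{3.2}$$
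Here $D_l=A_{j_l}+u_lB_{j_l}$ and
$$\varpi=\mathop{\mathbb E}_{g,h}\prod_{l=1}^p(1+r\xi_l),\qquad \xi_l=h_{j_l}-\bar h+\omega_lu_lg_{j_l},$$
where $\omega_l$ is $\bar\omega$ for odd $l$ and $\omega$ for even $l$.

We claim that $\varpi\ge0$. By Wick's formula, $\varpi$ is a sum over the partial matchings of $[p]$, in which the edge $\{l,l'\}$ has weight
$$r^2\,\mathbb E[\xi_l\xi_{l'}]=r^2\,\mathbf 1[j_l=j_{l'}]\,(1+\omega_l\omega_{l'}u_lu_{l'})-\frac1{4p}.$$
The first term is nonnegative because $\omega_l\omega_{l'}=\pm1$. Expand the products, and group the terms by the set of edges that use the first term. This writes $\varpi$ as a nonnegative combination of the numbers $\kappa_0,\dots,\kappa_p$, where $\kappa_s$ is the sum of $(-1/4p)^{|\mathcal M|}$ over the partial matchings $\mathcal M$ of $s$ points. We have
$$\kappa_0=\kappa_1=1,\qquad \kappa_{s+1}=\kappa_s-\frac s{4p}\kappa_{s-1}.$$
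By induction, $\kappa_{s+1}\ge\kappa_s/2>0$ for $s\le p$. This proves the claim.

The average of $1+r\xi_l$ over $(j_l,u_l)$ is identically 1, and so is its average over the Gaussians. Hence $\varpi$ is a probability density under which each pair $(j_l,u_l)$ is uniform. By Hölder's inequality, the trace in (3.2) has absolute value at most $\frac1p\sum_l\|D_l\|_p^p$. So $\mathbb E\|Y\|_p^p$ is at most the right side of (3.1).

Now condition on the signs $x_j$ of the $g_j$. Jensen's inequality gives (3.1) for $\zeta=\omega r\sqrt{2/\pi}$. The left side of (3.1) is convex in $\zeta$, and the convex hull of these four points contains the disk of radius $r/\sqrt\pi$. ∎

**Theorem 3.2** (moment bound). *Let $W$ be a matrix-valued function on $\mathcal V\times\{0,1\}^t$ of the form $W(V,u)=\sum_{|S|\ge d}W_S(V)\chi_S(u)$. Put $\overline W(x)=\mathbb E_V\,W(V,x|_V)$. Then for every even $p\ge2$,*
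$$\|\overline W\|_{(p)}\le(4\pi p/m)^{d/2}\,\|W\|_{(p)}.$$

*Proof.* Let $r=\sqrt{m/(4\pi p)}$. If $r\le1$, the claim follows from Jensen's inequality. Otherwise, define
$$W_\zeta(x)=\mathbb E_V\sum_S\zeta^{|S|}W_S(V)\chi_S(x|_V).$$
This function is obtained from $W$ by applying, in each block in turn, the linear map that takes $A_j+uB_j$ to $\frac1m\sum_j(A_j+\zeta x_jB_j)$. Applying Lemma 3.1 with the variables of the other blocks fixed, we get $\|W_\zeta\|_{(p)}\le\|W\|_{(p)}$ for $|\zeta|=r$. Since $W_\zeta/\zeta^d$ is a polynomial in $\zeta$, the maximum principle yields $\|W_1\|_{(p)}\le r^{-d}\|W\|_{(p)}$. ∎

## 4. Pattern matrix method for asymmetric communication

*Proof of Theorem 1.2.* We first remove Bob's messages by a standard use of teleportation. Add $b$ EPR pairs to the shared state. Alice runs her whole side of the protocol, using her halves of these pairs in place of Bob's messages, and sends her $a$ qubits at once. Bob then runs his side, and performs the teleportation measurement whenever he would have sent a qubit.

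With probability exactly $4^{-b}$, no measurement calls for a correction, and in that event the original protocol has been carried out. Bob outputs its answer in that event and 0 otherwise. Therefore the expected output of the original protocol is
$$4^b\operatorname{tr}(\varrho_xO_{V,w}),\qquad\|O_{V,w}\|\le1,$$
where $\varrho_x$ is Bob's state after Alice's message.

The marginal $\sigma_0$ of $\varrho_x$ outside the message does not depend on $x$. Averaging $\varrho_x$ over the $4^a$ Pauli conjugations of the message gives $\sigma=\sigma_0\otimes I/2^a$. So $\varrho_x\preceq4^a\sigma$. We restrict all operators to the support of $\sigma$.

Let $h(z)$ be the expected output when $x$ and $V$ are uniform and $w=x|_V\oplus z$. Then $|h|\le1$ everywhere, and $|h-f|\le2\delta$ on the domain of $f$. No polynomial of degree less than $d$ is within $\epsilon-2\delta$ of $h$. By duality, there is $\psi$ with $\sum|\psi|\le1$, with $\hat\psi(S)=0$ for $|S|<d$, and with
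$$\epsilon-2\delta<\sum_z\psi(z)h(z)=4^b\,\mathbb E_x\operatorname{tr}(\varrho_x\overline W(x)),\qquad W(V,u)=\sum_z\psi(z)O_{V,u\oplus z}.\tag{4.1}$$
Note that $\|W(V,u)\|\le1$ and that $W$ has no terms of degree less than $d$ in $u$.

Let $p$ be even, let $p'$ be its conjugate exponent, and put $s=\sigma^{1/(2p)}$. By Hölder's inequality, $\|sW(V,u)s\|_p\le1$. The matrix $D=s^{-1}\varrho_xs^{-1}$ satisfies $0\preceq D\preceq4^a\sigma^{1/p'}$. Since $p'-1\le1$, operator monotonicity gives $D^{p'-1}\preceq4^{a(p'-1)}s^2$. Hence
$$\operatorname{tr}D^{p'}\le4^{a(p'-1)}\operatorname{tr}(Ds^2)=4^{a(p'-1)},$$
that is, $\|D\|_{p'}\le4^{a/p}$. Apply Hölder's inequality in (4.1), and Theorem 3.2 to $sWs$:
$$\epsilon-2\delta<4^b\,4^{a/p}\,(4\pi p/m)^{d/2}.$$
Finally, take $p=2+2\lfloor a/d\rfloor$. Then $4^{a/p}\le2^d$, and the right side is at most $4^b\,(32\pi(1+a/d)/m)^{d/2}$. Since $32\pi<101$, the theorem follows. ∎

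For $p=2$, Parseval's identity improves the factor in Theorem 3.2 to $m^{-d/2}$. The same proof then gives $b+a/2\ge\frac d4\log m-\frac12\log\frac1{\epsilon-2\delta}$, which recovers Theorem 1.1 for small $m$ as well.

*Proof of Corollary 1.3.* Give Alice the set $\{(j,x_j):j\in[n]\}$ and Bob the set $\{(V_i,1-w_i):i\in[t]\}$, where $V_i$ is the element of $V$ in block $i$. These sets meet exactly when $\mathrm{OR}(x|_V\oplus w)$ is true. Now use Theorem 1.2 with $\deg_{1/3}(\mathrm{OR}_t)=\Theta(\sqrt t)$ [15]. ∎

**Proposition 4.1** (tightness). *If $f$ has a decision tree of depth $D$, then for every $s\in[m]$ its pattern matrix has a deterministic protocol with $a\le Ds$ and $b\le D(\lceil\log(m/s)\rceil+1)$.*

*Proof.* Divide each block into intervals of length at most $s$. To make query $i$, Bob names the interval containing $V_i$, Alice sends her bits in that interval, and Bob announces the result. ∎

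For $a=ds$ and $s\le m/202^2$, Theorem 1.2 gives $b\ge\frac d8\log(m/s)-O(1)$ at constant $\epsilon-2\delta$. This matches Proposition 4.1 when $D=O(d)$.

## 5. Weak commitments

We turn to Theorem 1.4. Let $N$ be a sufficiently large power of 16, and set
$$\mu=N^{-1/4},\qquad\rho=1/\log N,\qquad T=N^{3/4},\qquad k=N^4,$$
$$K=2\sqrt{2\log N},\qquad\beta=\frac{96K^2}{\rho\mu},\qquad\lambda=\frac{8\mu}{\rho N},\qquad\Delta=\frac{T\rho\mu}2.$$
The notation $\tilde O$ hides powers of $\log N$. On a qubit, define
$$C=|0\rangle\langle1|,\quad X=C+C^*,\quad Y=\mathrm i(C^*-C),\quad\nu=C^*C,\quad R=C+\mu C^*.$$
Then
$$R^*R=\mu^2+(1-\mu^2)\nu,\qquad R+R^*=(1+\mu)X,\qquad Y=\frac{\mathrm i(R^*-R)}{1-\mu}.$$
A sign $x$ is committed by the state $\psi_x=(|0\rangle+x\sqrt\mu\,|1\rangle)/\sqrt{1+\mu}$.

Consider three registers $Z,A,B$ of $N$ qubits each. We write $O_i^U$ for the operator $O$ on qubit $i$ of register $U$, and put $\mathcal D=\sum_i\nu_i^Z$.

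A *challenge* is a vector $\gamma\in\{-1,1\}^N$ from a fixed $(2\log N)$-wise independent distribution with uniform marginals. It is generated in the standard way from a uniform *seed* of $2\log^2N$ bits. For operators $O_1,\dots,O_N$, put $O_\gamma=N^{-1/2}\sum_i\gamma_iO_i$. An *answer* is a pair $\alpha=(\alpha^A,\alpha^B)$ of numbers from $\{j/\sqrt N:j\in\mathbb Z,\ |j|\le N\}$. Define
$$\mathrm{Cor}=\frac1N\sum_i\Big(X_i^ZX_i^AX_i^B-\frac{2\rho}\mu\,\nu_i^A\nu_i^B\Big)-\frac{\rho\mu}4,$$
$$\mathrm{Pen}(\gamma,\alpha)=\frac{\rho\mu}4+\beta\sum_{U\in\{A,B\}}\Big(\frac1N\sum_i(R^*R)_i^U-(1+\mu)\sqrt\mu\,\alpha^UX_\gamma^U+\mu(\alpha^U)^2\Big).$$
The *score operator* for $T$ challenges and answers is
$$S=\sum_{j=1}^T\big(\mathrm{Cor}-\mathrm{Pen}(\gamma_j,\alpha_j)\big).$$
It is a real polynomial in the operators $X_i^Z,X_i^U,\nu_i^U$. Each monomial involves a qubit at most once, and the absolute values of the coefficients sum to $\tilde O(N^{15/8})$.

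**Lemma 5.1** (honest score). *Fix $z\in\{-1,1\}^N$. Let $(x_i,y_i)$ be independent pairs of uniform signs with $\mathbb E[x_iy_i]=\rho z_i$. Suppose that $X_i^Z$ has value $z_i$, and that $A,B$ hold $\bigotimes\psi_{x_i}$ and $\bigotimes\psi_{y_i}$. If independent challenges $\gamma$ are answered by $N^{-1/2}(\langle\gamma,x\rangle,\langle\gamma,y\rangle)$, then the expectation of $S$ is at least $2\Delta$.*

*Proof.* In the state $\psi_x$, the operators $X$, $\nu$, $R^*R$ have expectations $2x\sqrt\mu/(1+\mu)$, $\mu/(1+\mu)$, $\mu$. The term of $\mathrm{Pen}$ indexed by $U$ therefore has expectation $\mu(1-(\alpha^U)^2)$, which averages to zero. Each round contributes $2\rho\mu/(1+\mu)^2-\rho\mu/2\ge\rho\mu$. ∎

The next lemma is the heart of the lower bound. It provides an operator that is large when the challenge arrives, is small after a consistent answer, and changes slowly under queries.

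**Lemma 5.2.** *There are Hermitian operators $\Gamma_\gamma$ of norm $\tilde O(N^{5/4})$ such that:*

1. $\mathbb E_\gamma\Gamma_\gamma\succeq\mathrm{Cor}-\lambda\mathcal D$;
2. $\Gamma_\gamma\preceq\mathrm{Pen}(\gamma,\alpha)$ *for every answer $\alpha$;*
3. $\|X_i^Z\Gamma_\gamma X_i^Z-\Gamma_\gamma\|\le4K/\sqrt N$ *for every $i$.*

*Proof.* Consider three choices of a register $U$ and operators $P_1,\dots,P_N$:
$$(U,P_i)=(A,\,-Y_i^ZX_i^B),\qquad(B,\,-Y_i^ZX_i^A),\qquad(A,\,X_i^ZY_i^B).$$
In each case the $Y_i^U$ and $P_i$ are commuting Hermitian involutions, and the $P_i$ do not act on $U$. Let $\phi$ clip a real number to $[-K,K]$. For choice $l=1,2,3$, define
$$\Gamma^{(l)}_\gamma=\phi(Y_\gamma^U)\,\phi(P_\gamma)-K\,|Y_\gamma^U-\phi(Y_\gamma^U)|.$$Then put
$$\Gamma_\gamma=\sum_{l=1}^3\Gamma_\gamma^{(l)}-\beta\sum_{U\in\{A,B\}}\Big((R_\gamma^U)^*R_\gamma^U-\frac1N\sum_i(R^*R)_i^U\Big).\tag{5.1}$$
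The norm bound is immediate.

*Part 1.* The second sum in (5.1) has mean zero, by pairwise independence. Fix $l$ and a joint eigenvector of the $Y_i^U$ and $P_i$. By the moment bound of order $2\log N$, each of $|Y_\gamma^U|$ and $|P_\gamma|$ exceeds $K$ with probability at most $N^{-2}$. Outside these events $\Gamma_\gamma^{(l)}=Y_\gamma^UP_\gamma$, and the two always differ by at most $3N$. Since $\mathbb E_\gamma Y_\gamma^UP_\gamma=\frac1N\sum_iY_i^UP_i$, we obtain
$$\mathbb E_\gamma\Gamma_\gamma\succeq\frac1N\sum_i\big(-Y_i^ZY_i^AX_i^B-Y_i^ZX_i^AY_i^B+X_i^ZY_i^AY_i^B\big)-\frac{18}N.$$
Substituting $C=(X+\mathrm iY)/2$ shows that the $i$th summand equals
$$X_i^ZX_i^AX_i^B-4(E+E^*),\qquad E=(C_i^Z)^*C_i^AC_i^B.$$
For every $\kappa>0$, we have $E+E^*\preceq\kappa\,\nu_i^A\nu_i^B+\nu_i^Z/\kappa$. Take $\kappa=\rho/(2\mu)$, and note that $18/N\le\rho\mu/4$.

*Part 2.* Put $E_U=R_\gamma^U-\sqrt\mu\,\alpha^U$, so that $Y_\gamma^U=\mathrm i(E_U^*-E_U)/(1-\mu)$. The operator $\phi(P_\gamma)$ commutes with $E_U$ and has norm at most $K$. Completing the square,
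$$\Gamma_\gamma^{(l)}\preceq Y_\gamma^U\phi(P_\gamma)\preceq\frac1{1-\mu}\Big(\frac\beta4E_U^*E_U+\frac{4K^2}\beta\Big)\preceq\frac\beta2E_U^*E_U+\frac{8K^2}\beta.$$
So $\sum_l\Gamma_\gamma^{(l)}\preceq\beta(E_A^*E_A+E_B^*E_B)+\rho\mu/4$. Substitute this in (5.1), and expand
$$E_U^*E_U=(R_\gamma^U)^*R_\gamma^U-(1+\mu)\sqrt\mu\,\alpha^UX_\gamma^U+\mu(\alpha^U)^2.$$

*Part 3.* Conjugation by $X_i^Z$ negates $P_i$ in the first two choices and fixes everything else. In each of those choices it replaces $P_\gamma$ by a commuting operator at distance $2/\sqrt N$, and $\phi$ is 1-Lipschitz. ∎

## 6. The hard problem

We now realize the registers $A$ and $B$ by classical tables. Let $\mathbb F$ be a field whose order $M$ is a sufficiently large constant power of $N$. Fix distinct $\theta_1,\dots,\theta_N\in\mathbb F$, and let $\chi(v)=(-1)^{\operatorname{Tr}v}$. A quantity is *negligible* if it is at most $N^c/\sqrt M$, for an absolute constant $c$ that does not depend on $M$.

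### 6.1. Transcripts

The input to one *copy* consists of $z\in\{-1,1\}^N$ and $2N$ tables $H_i^U\colon\mathbb F\to\{-1,1\}$. A *commitment* is a pair $(\pi^A,\pi^B)$ of polynomials over $\mathbb F$ of degree less than $4T$. It determines the numbers
$$\xi_i^U=M^{-1/2}\sum_{v\in\mathbb F}\chi(\pi^U(\theta_i)\,v)\,H_i^U(v).$$
The *numerical score* $\hat S$ is obtained from $S$ by the substitutions
$$X_i^Z\mapsto z_i,\qquad X_i^U\mapsto\xi_i^U,\qquad\nu_i^U\mapsto((\xi_i^U)^2-1)/2.$$

We take $k$ copies and write $(z,H)$ for their combined input. A *transcript* lists $k$ commitments, followed by $T$ rounds, each consisting of $k$ seeds and then $k$ answers. It *wins* if its scores satisfy
$$\max_c|\hat S_c|\le N^2\qquad\text{and}\qquad\sum_{c=1}^k\hat S_c\ge k\Delta.$$
A further table $G$ assigns $k$ seeds to every transcript prefix that ends just before a round. A transcript is *valid* for $(z,H,G)$ if it wins and the seeds of each round are the value of $G$ on the preceding prefix.

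### 6.2. Oscillators

To analyze a uniformly random $(z,H)$, place it in uniform superposition and work in the Hadamard basis. Each input bit is then a qubit that starts in $|0\rangle$. Its value is the observable $X$, and a phase query to it applies $X$. In each copy, the qubits of $z$ form the register $Z$.

Regard the qubit of entry $v$ of a table as the lowest two levels of a harmonic oscillator with annihilation operator $\mathsf a_v$. On these levels, $X$ agrees with the Hermitian operator
$$\mathsf p_v=\mathsf a_v+\mathsf a_v^*-\mathsf a_v^*\mathsf a_v^*\mathsf a_v-\mathsf a_v^*\mathsf a_v\mathsf a_v.$$
The operators $\mathsf b_\omega=M^{-1/2}\sum_v\chi(\omega v)\mathsf a_v$, for $\omega\in\mathbb F$, give a second decomposition of the same space into independent oscillators.

Given a commitment, *qubit $i$ of register $U$* is defined to be the least significant bit of the occupation number of $\mathsf b_{\pi^U(\theta_i)}$ in the table $H_i^U$. All operators of Section 5 now act on the space of one copy.

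For one copy, we use three further objects:

- $\mathcal H$ is the subspace in which every $\mathsf a$-oscillator is in level 0 or 1, and each table holds at most $N^5$ quanta.
- $\Pi$ is the projection onto the states in which no $\mathsf b$-oscillator holds two or more quanta.
- $\tilde S$ is obtained from $\hat S$ by replacing each $\xi_i^U$ with $\mathsf b+\mathsf b^*$, where $\mathsf b$ is the oscillator selected by the commitment.

**Lemma 6.1.** *Let $\psi\in\mathcal H$ be a unit vector.*

1. *$\|(\hat S-\tilde S)\psi\|$ is negligible.*
2. *$\Pi\tilde S\Pi=S\Pi=\Pi S$ and $\|\tilde S\Pi\|\le N^2$.*
3. *Let $\Phi$ be either $\Pi$ or a Hermitian operator on $Z,A,B$ of norm at most $N^2$. For every table entry, $\langle\mathsf p_v\psi,\Phi\mathsf p_v\psi\rangle-\langle\psi,\Phi\psi\rangle$ is negligible.*

*Proof.* On states with $O(N^5)$ quanta per table, every annihilation or creation operator has norm $O(N^{5/2})$. We use this throughout.

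*Part 1.* On states whose $\mathsf a$-occupations are 0 or 1,
$$\xi-(\mathsf b+\mathsf b^*)=-M^{-1/2}\sum_v\pm\,\mathsf a_v^*\mathsf a_v^*\mathsf a_v.$$
Distinct basis states of this kind have orthogonal images, of norm $\sqrt{2l/M}$ when the table holds $l$ quanta. Multiplication by $\xi$ keeps the occupations at 0 or 1. Each monomial of $\hat S$ has at most four factors $\xi$, so we may replace them one at a time.

*Part 2.* Compressed to levels 0 and 1, the operators $\mathsf b+\mathsf b^*$ and $((\mathsf b+\mathsf b^*)^2-1)/2$ become $X$ and $\nu$. Both have norm at most 2 on those levels. Each monomial of $S$ involves a table at most once, and $S$ commutes with $\Pi$. The claims follow from the bound on the coefficients of $S$.

*Part 3.* Since $\mathsf p_v^2\psi=\psi$, the difference equals $\langle\mathsf p_v\psi,[\Phi,\mathsf p_v]\psi\rangle$. By the Leibniz rule and by taking adjoints, it suffices to show that $[\Phi,\mathsf a_v^*]$ is negligible on states with $l=O(N^5)$ quanta in this table. Write $\mathsf a_v^*=M^{-1/2}\sum_\omega\pm\mathsf b_\omega^*$.

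An operator on $Z,A,B$ commutes with all but one of these terms, and it changes the number of quanta in the table by at most one. This settles that case.

For $\Pi$, we have $[\mathsf a_v^*,\Pi]=(1-\Pi)\mathsf a_v^*\Pi$, because adding a quantum cannot remove a double occupation. This operator maps distinct $\mathsf b$-basis states to orthogonal vectors, of norm at most $\sqrt{2l/M}$. ∎

## 7. The protocol

Consider the following *honest procedure* on input $(z,H,G)$.

1. For each copy, draw $x,y$ as in Lemma 5.1.
2. Compute $\pi^A$ from $x$, and $\pi^B$ from $y$, as described below.
3. In each round, read the seeds from $G$ and answer as in Lemma 5.1.

To compute $\pi^A$, define amplitudes $a(e)=\prod_ia_i(e_i)$ for $e\in\mathbb F^N$, where
$$a_i(0)=\frac1{\sqrt{1+\mu}},\qquad a_i(v)=\frac{x_i\sqrt\mu}{\sqrt{(1+\mu)(M-1)}}\quad(v\ne0).$$
Prepare $\sum_ea(e)|e\rangle$, restricted to vectors with at most $2T$ nonzero entries and renormalized. Since $T=\mu N$, the discarded weight is at most $\exp(-T/3)$.

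Apply the phase $\prod_{i:e_i\ne0}H_i^A(e_i)$, using $2T$ queries. Replace $|e\rangle$ by $|(\sum_ie_i\theta_i^l)_{0\le l<4T}\rangle$. This map is injective on the vectors present, because any $4T$ columns of the Vandermonde matrix are independent. Finally, apply the Fourier transform on $\mathbb F^{4T}$ and measure. The outcome lists the coefficients of $\pi^A$.

**Lemma 7.1.** *On a uniformly random $(z,H,G)$, the honest procedure outputs a valid transcript with probability $1-o(1)$.*

*Proof.* Fix $z,x,y$, and put $H$ in superposition. Given the outcome $\pi^A$, the tables $H^A$ of a copy are in a state proportional to
$$\sum_ea(e)\prod_i\chi(\pi^A(\theta_i)e_i)\,|e\rangle.$$
Here $|e\rangle$ has one quantum at entry $e_i$ of table $i$ when $e_i\ne0$, and none in that table otherwise. Up to a negligible error, this is the state in which $A$ holds $\bigotimes\psi_{x_i}$ and all other $\mathsf b$-oscillators are empty. The same holds for $B$. Each table holds at most one quantum, so the actual state lies in $\mathcal H$ and in the range of $\Pi$.

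The seeds are independent and uniform, since $G$ is read at distinct points. By Lemmas 5.1 and 6.1, the scores $\hat S_c$ are independent, with mean at least $2\Delta-o(1)$ and second moment at most $2N^4$. By Chebyshev's inequality, $\sum\hat S_c\ge k\Delta$ except with probability $O(N^4/(k\Delta^2))=o(1)$.

By Hoeffding's inequality and a union bound, with probability $1-o(1)$ every number $\xi_i^U$ is at most $\log N$ in absolute value, for every possible commitment. In that case $\max_c|\hat S_c|\le N^2$. ∎

Call $(z,H,G)$ *good* if the honest procedure succeeds on it with probability at least $2/3$. By Lemma 7.1, a $1-o(1)$ fraction of triples are good.

**Definition 7.2.** An input to $f_N$ is a good triple $(z,H,G)$ together with a table $J$ that has one sign for each transcript. We set $f_N=1$ if $J\equiv1$. We set $f_N=-1$ if $J$ equals $-1$ exactly on the valid transcripts. No other inputs are in the domain.

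**Theorem 7.3.** *For every fixed gadget $g$, we have $Q^*_{1/3}(f_N\circ g)=O(N^{19/4}\log^2N)$.*

*Proof.* The players run the honest procedure and output the entry of $J$ at the resulting transcript.

Step 1 needs no communication. Let $(\mathsf x,\mathsf y)$ be the gadget inputs for $z_i$. The players share a uniform sign $s$ and a uniform $\mathsf y^*\in\mathcal Y$. Alice sets $x_i=s\,g(\mathsf x,\mathsf y^*)$. If $\mathsf y=\mathsf y^*$, Bob sets $y_i=s$ with probability $\rho|\mathcal Y|\le1$. In all other cases he uses a fresh uniform sign. Both signs are uniform, and $\mathbb E[x_iy_i]=\rho z_i$.

In Step 2, Alice computes the polynomials $\pi^A$ and Bob the polynomials $\pi^B$, and they announce them. A query to $H$ in superposition costs $O(\log N)$ qubits, as in [6]. The total is $O(kT\log N)$.

In Step 3, both players know the transcript so far, so each bit of $G$ or $J$ costs $O(1)$ to read. Each player computes his or her part of the answers locally and announces it. The total is $O(kT\log^2N)$. ∎

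## 8. The query lower bound

We first analyze an *interactive game*. A prover has quantum query access to a uniformly random $(z,H)$. It announces $k$ commitments. In each of $T$ rounds, it receives $k$ fresh uniform seeds and announces $k$ answers. Put
$$L=T\lambda+\frac{4K}{\sqrt N},\qquad q_0=\Big\lfloor\frac{k\Delta}{8L}\Big\rfloor=\Theta\Big(\frac{N^5}{\log^2N}\Big).$$

**Lemma 8.1.** *A prover that makes at most $q_0$ queries wins the interactive game with probability at most $\exp(-N^{0.8})$.*

*Proof.* Purify the input as in Section 6.2. The state of each copy always lies in $\mathcal H$.

For each copy we define an operator $\Phi$ that depends on the transcript so far. Before the first round, and after round $j$, it equals
$$\Phi_0=T\lambda\mathcal D,\qquad\Phi_j=(T-j)\lambda\mathcal D+\sum_{l\le j}\big(\mathrm{Cor}-\mathrm{Pen}(\gamma_l,\alpha_l)\big).$$
Between the challenge and the answer of round $j$, it equals
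$$\Phi_j'=\Phi_{j-1}-\lambda\mathcal D+\mathrm{Cor}-\Gamma_{\gamma_j}.$$
Note that $\Phi_0$ does not depend on the commitment, that $\Phi_T=S$, and that $\|\Phi\|\le N^2$ at all times. By Lemma 5.2,
$$\mathbb E_{\gamma_j}\Phi_j'\preceq\Phi_{j-1},\qquad\Phi_j\preceq\Phi_j',\qquad\|X_i^Z\Phi X_i^Z-\Phi\|\le L.\tag{8.1}$$

Let $\eta=N^{-3.6}$ and $\tau=\eta^2N^4$. Let $B_0=N^{O(1)}$, independent of $M$, bound the norm of $1+\eta\tilde S/2$ on states with at most $N^5$ quanta per table. Define
$$\Lambda=1+\eta\Phi+\frac{2B_0^2}\tau(1-\Pi)\ \succeq\ \frac12.$$
The *potential* is the expectation of $\Lambda_1\otimes\cdots\otimes\Lambda_k$, with one factor for each copy. It starts at 1.

*Growth of the potential.* The prover's own operations and measurements do not affect the input registers, so they preserve the potential on average. The challenges are independent of each other and of the state. By (8.1), neither the challenges nor the answers increase the potential on average.

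A query is a direct sum, over addresses, of flips of one input qubit. For a unit vector in $\mathcal H$, such a flip changes the expectation of $\Lambda$ by at most $\eta L$. For bits of $z$ this follows from (8.1). For bits of $H$ it follows from Lemma 6.1(3), once $M$ is large enough. Since $\Lambda\succeq1/2$ and the other tensor factors are positive, a query multiplies the potential by at most $1+2\eta L$.

The expected final potential is therefore at most
$$\exp(2\eta Lq_0)\le\exp(\eta k\Delta/4).\tag{8.2}$$

*The final potential.* Let $\psi\in\mathcal H$ be a unit vector, and put $D=1+\eta\tilde S/2$. By Lemma 6.1(2),
$$\|D\Pi\psi\|^2\le\langle\psi,(1+\eta S)\psi\rangle+\tau/4.$$
Also, $\|D(1-\Pi)\psi\|\le B_0\|(1-\Pi)\psi\|$. Combine these bounds using $(u+v)^2\le(1+\tau)u^2+(1+1/\tau)v^2$, and apply Lemma 6.1(1). We obtain
$$\|(1+\eta\hat S/2)\psi\|^2\le(1+2\tau)\,\langle\psi,\Lambda\psi\rangle.$$
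This is an inequality between positive forms on $\mathcal H$, so it tensorizes. With (8.2), it gives
$$\mathbb E\prod_c(1+\eta\hat S_c/2)^2\le\exp(2k\tau+\eta k\Delta/4).$$
On a winning transcript the product is at least $\exp(\eta k\Delta-k\tau)$. So the prover wins with probability at most $\exp(3k\tau-\frac34\eta k\Delta)$. Finally, $k\tau=N^{0.8}$ and $\eta k\Delta=N^{0.9}/(2\log N)$. ∎

**Theorem 8.2.** *An algorithm that makes at most $q_0$ queries to $(z,H)$ and $N^{O(1)}$ queries to $G$ outputs a valid transcript for a uniformly random $(z,H,G)$ with probability at most $\exp(-N^{0.7})$.*

*Proof.* Apply Theorem 2.2 for each fixed $(z,H)$. Let $\sigma$ be the output transcript and $P_j$ its prefix before round $j$. The predicate says that $\sigma$ wins, that the $P_j$ are its prefixes, and that the $\Theta_j$ are its seeds. The algorithm $\mathcal S$ makes at most $q_0$ queries to $(z,H)$.

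Suppose that the predicate holds and the points were announced out of order. Then some $P_{j+1}$ was announced before $\Theta_j$ was drawn, although it contains $\Theta_j$. This has probability at most $T^22^{-k}$.

If the points were announced in order, then $\mathcal S$ has won the interactive game. Indeed, $P_1$ lists the commitments, and the answers of round $j$ can be read from $P_{j+1}$, or from $\sigma$ when $j=T$.

By Lemma 8.1, the original success probability is at most
$$N^{O(T)}\big(\exp(-N^{0.8})+T^22^{-k}\big)\le\exp(-N^{0.7}).\qquad∎$$

*Proof of Theorem 1.4.* The upper bound is Theorem 7.3. Suppose that an algorithm computes $f_N$ with at most $q_0$ queries. For every good triple, it distinguishes the two permitted tables $J$. Run it with $J\equiv1$ and measure a random query. By Theorem 2.1, this finds a valid transcript with probability $\Omega(q_0^{-2})$. Almost all triples are good, so this contradicts Theorem 8.2. ∎

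For the corollary we use Zhandry's indifferentiability theorem [21]. Let $G_0\colon\{0,1\}^{2\ell}\to\{0,1\}^\ell$ be uniformly random, and let $\mathrm{MD}$ be its prefix-free Merkle–Damgård iteration. The theorem gives a simulator that makes $\mathrm{poly}(\ell)$ queries to a random function $G'$ on long strings. A quantum distinguisher making $\mathrm{poly}(\ell)$ queries of length $\mathrm{poly}(\ell)$ has advantage $o(1)$ in telling $(G_0,\mathrm{MD})$ from the pair (simulator, $G'$).

*Proof of Corollary 1.5.* Let $\ell=\lceil N^\delta\rceil$. The input is $(z,H,G_0)$, which has $2^{O(\ell)}$ bits. Define $G$ on a prefix by concatenating the values of $\mathrm{MD}$ on that prefix followed by a counter. Here each message is padded to whole blocks, and a flag bit marks the last block. The task is to output a valid transcript, under the promise that the honest procedure succeeds with probability at least $2/3$.

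By indifferentiability and Lemma 7.1, almost all inputs satisfy the promise. The players can reuse chaining values, so the cost in Theorem 7.3 changes by at most a constant factor.

Suppose that an algorithm solves the problem with $q_0$ queries. Validity can be checked with $N^{O(1)}$ calls to $\mathrm{MD}$. So the algorithm still succeeds with constant probability when $(G_0,\mathrm{MD})$ is replaced by the simulator and $G'$. The simulator makes no queries to $(z,H)$, and $G$ is now uniformly random. This contradicts Theorem 8.2. ∎

## 9. Related work

Asymmetric communication was studied systematically by Miltersen, Nisan, Safra, and Wigderson [14], in connection with data structures. Several special cases are close to Theorem 1.2:

- Jain, Radhakrishnan, and Sen [10] proved a quantum trade-off for the index function, which is essentially the case $t=1$.
- Ben-Aroya, Regev, and de Wolf [4] used a matrix-valued hypercontractive inequality to bound random access codes for parities. That is a one-way problem, corresponding to $b=0$.
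- Yao and Zhou [20] recently gave an almost optimal asymmetric bound for disjointness by information-theoretic means.

Theorem 1.2 applies to every base function.

For randomized protocols, lossless lifting theorems are known with large gadgets [7, 9]. Anshu, Ben-David, and Kundu [2] lifted several adversary bounds with a constant-size gadget, as a step toward lifting $Q(f)$. Theorem 1.4 shows that for partial functions no constant-size gadget can give $Q^*_{1/3}(f\circ g)=\Omega(Q(f))$. In this respect approximate degree, which does lift without loss, behaves differently from the quantity it is used to bound.

## References

1. S. Aaronson, S. Ben-David, and R. Kothari, *Separations in query complexity using cheat sheets*, STOC 2016.
2. A. Anshu, S. Ben-David, and S. Kundu, *On query-to-communication lifting for adversary bounds*, arXiv:2012.03415.
3. R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf, *Quantum lower bounds by polynomials*, J. ACM, 2001.
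4. A. Ben-Aroya, O. Regev, and R. de Wolf, *A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs*, FOCS 2008.
5. C. H. Bennett, E. Bernstein, G. Brassard, and U. Vazirani, *Strengths and weaknesses of quantum computing*, SIAM J. Comput., 1997.
6. H. Buhrman, R. Cleve, and A. Wigderson, *Quantum vs. classical communication and computation*, STOC 1998.
7. A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir, and T. Pitassi, *Query-to-communication lifting using low-discrepancy gadgets*, SIAM J. Comput., 2021.
8. J. Don, S. Fehr, and C. Majenz, *The measure-and-reprogram technique 2.0: Multi-round Fiat–Shamir and more*, CRYPTO 2020.
9. M. Göös, T. Pitassi, and T. Watson, *Query-to-communication lifting for BPP*, FOCS 2017.
10. R. Jain, J. Radhakrishnan, and P. Sen, *Privacy and interaction in quantum communication complexity and a theorem about the relative entropy of quantum states*, FOCS 2002.
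11. S. P. Jordan et al., *Optimization by decoded quantum interferometry*, arXiv:2408.08292.
12. T. Lee and J. Roland, *A strong direct product theorem for quantum query complexity*, Comput. Complexity, 2013.
13. N. D. Mermin, *Extreme quantum entanglement in a superposition of macroscopically distinct states*, Phys. Rev. Lett., 1990.
14. P. B. Miltersen, N. Nisan, S. Safra, and A. Wigderson, *On data structures and asymmetric communication complexity*, J. Comput. System Sci., 1998.
15. N. Nisan and M. Szegedy, *On the degree of Boolean functions as real polynomials*, Comput. Complexity, 1994.
16. O. Regev, *On lattices, learning with errors, random linear codes, and cryptography*, J. ACM, 2009.
17. A. A. Sherstov, *The pattern matrix method*, SIAM J. Comput., 2011.
18. R. Špalek, *The multiplicative quantum adversary*, CCC 2008.
19. T. Yamakawa and M. Zhandry, *Verifiable quantum advantage without structure*, FOCS 2022.
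20. P. Yao and Y. Zhou, *Information potential: A variational approach to quantum information complexity*, arXiv:2609.39328.
21. M. Zhandry, *How to record quantum queries, and applications to quantum indifferentiability*, CRYPTO 2019.
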